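\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\T}{\mathbf T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\bc}{\mathbf c}

\title{On smooth ovals as rotation sets of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which convex bodies with $C^2$ boundary of positive curvature are rotation sets of homeomorphisms of the two-torus. They are exactly those whose tangent at every rational boundary point has rational slope. In particular, almost every translate of such a body is a rotation set, while some round discs are not. The obstruction applies to every rotation set with nonempty interior: a rational boundary point with a supporting line of irrational slope must be a corner.
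\end{abstract}

\tableofcontents

\section{Introduction}

The rotation set is the two-dimensional counterpart of Poincar\'e's rotation number. Let $F:\R^2\to\R^2$ lift a homeomorphism of $\T^2$ homotopic to the identity. Its \textit{rotation set} $\rho(F)$ consists of all limits of sequences
$$\frac{F^{n_i}(z_i)-z_i}{n_i},\qquad z_i\in\R^2,\quad n_i\to\infty .$$
Misiurewicz and Ziemian \cite{mz} proved that $\rho(F)$ is compact and convex. A basic problem of the theory is to decide which compact convex sets occur.

For sets with empty interior this is the subject of the Franks--Misiurewicz conjecture \cite{fm}; see \cite{lt,kps,ps}. We consider sets with nonempty interior. Kwapisz realized all polygons with rational vertices \cite{kw1}, and also a set with infinitely many extreme points \cite{kw2}. Boyland, de Carvalho and Hall \cite{bch} described a family containing sets with totally irrational extreme points. All these examples have countably many extreme points.

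In the other direction, D\'avalos \cite{dav} noted that no convex set was known to be excluded. He showed that if $\rho(F)$ is a rational polygon, then the displacements $F^n(z)-z$ stay at bounded distance from $n\rho(F)$. This bound was extended to all rotation sets with nonempty interior by Addas-Zanata \cite{az} for $C^{1+\epsilon}$ diffeomorphisms, and by Le Calvez and Tal \cite{lt} for homeomorphisms. Le Calvez and Tal also found the first obstruction: the boundary of $\rho(F)$ contains no segment of irrational slope with a rational point in its relative interior. This says nothing about strictly convex sets.

Call \textit{oval} a compact convex subset of $\R^2$ whose boundary is a $C^2$ curve of positive curvature. We solve the realization problem for ovals.

\begin{thmA}
An oval $K$ is the rotation set of a lift of a torus homeomorphism if and only if the tangent to $K$ at every point of $\partial K\cap\Q^2$ has rational slope.
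\end{thmA}

So the shape of an oval is never an obstruction, but its position with respect to $\Q^2$ can be.

\begin{cor}
\begin{enumerate}
\item If $K$ is an oval, then $K+v$ is a rotation set for all $v$ outside a countable union of curves, and is not a rotation set for a dense set of $v$.
\item Every disc with rational centre is a rotation set, whatever its radius. The disc with centre $(1,\sqrt2)$ and radius $\sqrt3$ is not.
\end{enumerate}
\end{cor}

The two implications are proved by different methods. The first one needs no regularity of the boundary. For sets with nonempty interior it contains the obstruction of Le Calvez and Tal.

\begin{thmB}
Suppose that $\rho(F)$ has nonempty interior. If $\rho(F)$ has only one supporting line at a rational boundary point, then this line has rational slope.
\end{thmB}

The second one is a construction, and takes most of the article.

\begin{thmC}
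Let $K$ be an oval whose tangent at every rational boundary point has rational slope. Then $K=\rho(F)$ for a lift $F$ of some torus homeomorphism.
\end{thmC}

We make no claim about the smoothness of this homeomorphism.

Several tools come from earlier work. Bounding leaves by means of transverse loops is done in \cite{kt,dav}. The sets of \S\ref{sec.height} are close to the stable sets at infinity of \cite{kpr}. Inverse limits are used as in \cite{bm,bch}. Describing corner cutting by matrices with nonnegative minors is classical in spline theory \cite{gm}.

Section \ref{sec.prel} collects the results that we quote. In Section \ref{sec.A} we deduce Theorem A and the Corollary from Theorems B and C. These two theorems are proved in Sections \ref{sec.B} and \ref{sec.C}, which are independent of each other.

\section{Preliminaries}\label{sec.prel}

\subsection{Notations}

A \textbf{lift} is always a lift to $\R^2$ of a continuous map of $\T^2=\R^2/\Z^2$ homotopic to the identity. The definition of $\rho(F)$ makes sense for any lift. An object on $\R^n$ is \textbf{periodic} if it is invariant under $\Z^n$. Smooth means $C^\infty$.

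\subsection{The rotation set}

For $q\ge1$ and $p\in\Z^2$ we have $\rho(F^q-p)=q\rho(F)-p$. In the next two theorems $F$ lifts a homeomorphism.

\begin{theorem}[\cite{fr}]\label{t.franks}
If $p/q$ is interior to $\rho(F)$, with $p\in\Z^2$ and $q\ge1$, then $F^q(z)=z+p$ for some $z$.
\end{theorem}

\begin{theorem}[\cite{lt}]\label{t.dev}
If $\rho(F)$ has nonempty interior, there is $L$ such that $F^n(z)-z$ is at distance at most $L$ from $n\rho(F)$, for all $z$ and all $n\ge0$.
\end{theorem}

\subsection{Brouwer theory}

\begin{theorem}[\cite{bcl,lc}]\label{t.fol}
Let $F$ lift a homeomorphism. There is an isotopy $(F_t)_{t\in[0,1]}$ from the identity to $F$, commuting with integer translations, with the following property. If $\Sigma$ is the set of points fixed by every $F_t$, there is a periodic oriented topological foliation $\cF$ of $\R^2\setminus\Sigma$ such that each trajectory $t\mapsto F_t(z)$, $z\notin\Sigma$, is homotopic in $\R^2\setminus\Sigma$, with fixed endpoints, to a path positively transverse to $\cF$.
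\end{theorem}

Points of $\Sigma$ are called \textbf{singular}. Concatenating the paths of the theorem, we attach a \textbf{transverse path} to each orbit segment outside $\Sigma$. We use three standard facts.
\begin{itemize}
\item In the universal cover of a component of $\R^2\setminus\Sigma$, each leaf is a separating line, which a transverse path meets at most once.
\item A loop made of finitely many nontrivial positively transverse paths and arcs of leaves can be perturbed to a positively transverse loop.
\item A limit set of a bounded leaf either contains a singular point, or is a closed leaf, which then surrounds a singular point (Poincar\'e--Bendixson).
\end{itemize}

\subsection{Limits of homeomorphisms}

\begin{lemma}\label{l.brown}
If $F$ is a uniform limit of lifts of homeomorphisms, then $\rho(F)=\rho(G)$ for a lift $G$ of some homeomorphism.
\end{lemma}

\begin{proof}
Let $f$ be the map induced by $F$. Let $X$ be the inverse limit of $(\T^2,f)$, with shift homeomorphism $g$ and surjective projection $\pi:X\to\T^2$, so that $\pi g=f\pi$. Since $f$ is a uniform limit of homeomorphisms, $X$ is homeomorphic to $\T^2$ by Brown's theorem \cite{br}. Since $f$ is homotopic to the identity, $\pi$ induces an isomorphism in \v Cech cohomology. We may therefore identify $X$ with $\T^2$ so that $\pi$, and hence $g$, is homotopic to the identity. Suitable lifts satisfy $\Pi G=F\Pi$, where $\Pi$ is onto and at bounded distance from the identity. Hence $\rho(G)=\rho(F)$.
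\end{proof}

\subsection{Lattices}

We need the following form of the transference theorem \cite[Chapter XI]{cas}.

\begin{theorem}\label{t.transf}
There is a constant $C$ such that, for any norm on $\R^3$, if all nonzero vectors of $\Z^3$ have norm at least $\Lambda$, then every covector is within $C/\Lambda$ of an integer covector in the dual norm.
\end{theorem}

\section{Theorem A and the Corollary}\label{sec.A}

\noindent\textbf{Theorem A.} An oval has nonempty interior and one supporting line at each boundary point. So Theorem B gives necessity, and Theorem C gives sufficiency.

\medskip
\noindent\textbf{The Corollary.} If $v\notin\Q^2-\partial K$, the boundary of $K+v$ has no rational point, and $K+v$ is a rotation set. If the tangent at $w\in\partial K$ has irrational slope and $v\in\Q^2-w$, it is not. A circle with rational centre has a tangent of rational slope at each of its rational points. The circle with centre $(1,\sqrt2)$ and radius $\sqrt3$ passes through the origin with irrational slope.

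\section{Proof of Theorem B}\label{sec.B}

Suppose that the supporting line has irrational slope. Replacing $F$ by some $F^q-p$, we may assume that the rational point is $0$. Choose orthonormal linear coordinates $(\xi,\psi)$ with $\rho(F)\subset\{\psi\le0\}$. We call \textit{vertical} the direction in which $\xi$ is constant.

As the supporting line is unique, the cone over the interior of $\rho(F)$ is the whole half-plane $\{\psi<0\}$. Theorems \ref{t.franks} and \ref{t.dev} give
\begin{gather}
\text{if $p\in\Z^2$ and $\psi(p)<0$, then $F^q(z)=z+p$ for some $z$ and $q\geq 1$;}\label{e.per}\\
\psi(F^n(z)-z)\le L\quad\text{for all $z$ and all $n\ge0$.}\label{e.dev}
\end{gather}
Fix $(F_t)$, $\Sigma$ and $\cF$ as in Theorem \ref{t.fol}, and let $M$ bound the diameters of the trajectories.

We will find two long orbit segments at almost the same height, one going right and one going left. The height will force them to pass on the same side of certain singular points, and the foliation will forbid this.

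\subsection{A finite family of bounded leaves}

\begin{lemma}\label{l.leaves}
There are $R_0>0$ and a finite set $\cL$ of bounded leaves with the following property. If an orbit segment lies in $\{-1\le\psi\le L+2\}$, starts in $\{\xi<-R_0\}$ and ends in $\{\xi>R_0\}$, then its transverse path meets a leaf of $\cL$.
\end{lemma}

\begin{proof}
Apply \eqref{e.per} to two independent vectors. Let $\Gamma$ be the union of all integer translates of the two resulting complete trajectories. It is disjoint from $\Sigma$, and there is $D$ such that it meets every connected set of diameter at least $D$. The set $B$ of points whose trajectory $t\mapsto F_t(z)$ meets $\Gamma$ is closed, periodic and disjoint from $\Sigma$.

Let $z\in B$. In the universal cover, the leaf through $z$ separates the preimage of $z$ from its image. So for $z'$ near $z$, the transverse path from $F^{-1}(z')$ to $F(z')$ meets the leaf through $z$. By compactness there are bounded open sets $O_1,\dots,O_r$, whose integer translates cover $B$, and leaves $\lambda_1,\dots,\lambda_r$, such that this path meets $\lambda_i$ whenever $z'\in O_i$.

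We show that leaves are bounded. Take an orbit as in \eqref{e.per}. Define times $n_k$ by letting $n_{k+1}$ be the first visit to $B$ at a time $\ge n_k+3$, and say that this $k$-th visit is in $O_{i_k}+v_k$. Then $|v_{k+1}-v_k|\le D'$, where $D'$ does not depend on the orbit.

Consider the finite directed graph with an edge from $i$ to $i'$, labelled $v\in\Z^2$, whenever $|v|\le D'$ and a nontrivial positively transverse path goes from $\lambda_i$ to $\lambda_{i'}+v$. The orbit gives an infinite walk in this graph. Splitting the walk into simple cycles, we see that $p$ lies in the convex cone generated by the total labels of the simple cycles. This cone has finitely many rational generators and contains a half-plane with irrational boundary. So it is $\R^2$.

Each such label $a$ is the class of a positively transverse loop in $\T^2$. Leaves cross this loop in one direction only, so $\det(a,d)$ is bounded on one side, the same for all $a$, when $d$ is the displacement along an oriented arc of a leaf. Since the labels generate $\R^2$ as a cone, leaves are bounded.

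Finally let $R_0=D+M$. A segment as in the statement has an intermediate point in $B\cap\{|\xi|\le R_0\}$. Only finitely many sets $O_i+v$ meet the rectangle containing this point. Let $\cL$ consist of the corresponding leaves $\lambda_i+v$.
\end{proof}

\subsection{The height function}\label{sec.height}

For $s\in\R$, let $\Lambda_s$ be the union of the unbounded components of the closed set
$$\{z:\ \psi(F^{-n}(z))\ge s\ \text{ for all }n\ge0\}.$$
It is closed, $F^{-1}(\Lambda_s)\subset\Lambda_s$, and by \eqref{e.dev} we have $\{\psi\ge s+L\}\subset\Lambda_s\subset\{\psi\ge s\}$. Its complement $U_s$ is connected, because it is obtained by filling the bounded holes of the connected open set $\bigcup_{n\ge0}F^n\{\psi<s\}$.

Put $H(z)=\sup\{s:z\in\Lambda_s\}$. Then
$$\psi-L\le H\le\psi,\qquad H\circ F\le H,\qquad H(z+v)=H(z)+\psi(v)\quad(v\in\Z^2).$$

\begin{lemma}\label{l.cont}
If $x\in\Lambda_s$ is singular, some continuum in $\Lambda_s$ joins $x$ to $\{\psi\ge s+L\}$.
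\end{lemma}

\begin{proof}
Suppose not. The component of $x$ in $\Lambda_s$ is unbounded, so it contains continua $E\ni x$ of arbitrarily large diameter. All the continua $F^{-n}(E)$, $n\ge0$, contain $x$, so they lie in $\{s\le\psi<s+L\}$.

By \eqref{e.per} there are $y$ and $n$ with $\psi(F^{-n}(y))>\psi(y)+L+10$. Choose $E$ and $x'\in E$ with $|\xi(x')-\xi(x)|$ much larger than $nM+L$. Translate $y$ by an integer vector so that $s-5<\psi(y)<s$ and $\xi(y)$ is about halfway between $\xi(x)$ and $\xi(x')$. An arc $\gamma$ from $x$ to $x'$ close enough to $E$ lies above the level of $y$, and $F^{-n}(\gamma)$ lies below the level of $F^{-n}(y)$.

Move $\gamma$ and $y$ by the isotopy from the identity to $F^{-n}$. The total angle under which the point sees the arc varies continuously. It stays close to an odd multiple of $\pi$, since the endpoints stay far away on opposite sides. But it is close to $\pm\pi$ at the start and to $\mp\pi$ at the end, a contradiction.
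\end{proof}

\begin{lemma}\label{l.side}
Let $x$ be singular and $s\ne H(x)$. There are a closed set $E\ni x$, contained in a vertical strip, and a continuous branch $\vartheta$ of $\arg(\cdot-x)$ on $\R^2\setminus E$, with the following property. If $s$ strictly separates $H(x)$ from both $H(z)$ and $H(F(z))$, then $z,F(z)\notin E$, and the variation of $\arg(\cdot-x)$ along the trajectory of $z$ is $\vartheta(F(z))-\vartheta(z)$.
\end{lemma}

\begin{proof}
If $H(x)>s$, let $E\subset\Lambda_s$ be the continuum of Lemma \ref{l.cont} together with an upward vertical ray. If $H(x)<s$, let $E\subset U_s$ be an arc from $x$ to $\{\psi<s\}$ together with a downward vertical ray. In both cases $E$ joins $x$ to infinity, so a branch $\vartheta$ exists.

Where $z,F(z)\notin E$, the difference between the two quantities in the statement is a continuous function of $z$ with values in $2\pi\Z$. It vanishes if the trajectory of $z$ misses $E$. In the first case it is defined on the connected set $U_s$ and vanishes far down. In the second case it is defined on $F^{-1}(\Lambda_s)$ and vanishes outside a compact set, and all components of $F^{-1}(\Lambda_s)$ are unbounded. So it is zero in both cases.
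\end{proof}

\subsection{End of the proof}

For each of the two limit sets of each leaf of $\cL$, choose a singular point belonging to it or, if it is a closed leaf, surrounded by it. Let $X$ be the finite set of these points. Choose $s_0,\eta\in(0,1)$ with $|H(x)-s_0|>\eta$ for all $x\in X$. Apply Lemma \ref{l.side} to each $x\in X$, with $s=s_0+\eta$ if $H(x)>s_0$ and $s=s_0-\eta$ otherwise. Take $R>R_0$ such that $\{|\xi|<R\}$ contains the resulting sets $E$ and the closures of the leaves of $\cL$.

The slope is irrational, so there are $p\in\Z^2$ with $-\eta/2<\psi(p)<0$ and $\xi(p)$ arbitrarily large, of either sign. Along an orbit segment from $z$ to $z+p$, the function $H$ varies by less than $\eta/2$. Moreover, the values of $\xi$ on the integer vectors with $\psi$ in a given interval of length $\eta/2$ have bounded gaps, uniformly in the interval. After integer translations we thus get two orbit segments on which $|H-s_0|<\eta$. One goes from $\{\xi<-R\}$ to $\{\xi>R\}$, and the other goes in the opposite direction.

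Join their transverse paths into a loop $\gamma$ by two straight segments in $\{|\xi|>R\}$. By Lemma \ref{l.side}, $\gamma$ has winding number $0$ about every point of $X$.

By Lemma \ref{l.leaves}, $\gamma$ meets a leaf $\lambda\in\cL$. All its crossings with $\lambda$ have the same sign. So the winding number of $\gamma$ is monotone along $\lambda$, and jumps at each crossing. Each limit set of $\lambda$ contains a point not on $\gamma$, near which the winding number is constant. Hence there are finitely many crossings. It follows that $\gamma$ misses both limit sets, and has different winding numbers about them. Since $\gamma$ leaves the strip $\{|\xi|<R\}$, it also misses the disc bounded by a limit set that is a closed leaf. So $\gamma$ has different winding numbers about two points of $X$. This contradiction proves Theorem B. \qed

\section{Proof of Theorem C}\label{sec.C}

Fix an oval $K$ as in the statement.

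\subsection{Idea of the proof}

We approximate $K$ from inside by rational polygons, and build flows on $\T^3=\T^2\times\T^1$. Each side of a polygon is represented by a closed surface, a \textit{wall}. If the flow crosses no wall backwards, its time-one map has rotation set inside the polygon. The intersection curves of consecutive walls have the vertices as their mean velocities.

A flow can follow all intersection curves of nearby walls, except near the points where three walls meet. Around these points we leave small balls where the flow is provisional. The walls of the next polygon are positive combinations of the present ones, and the flow has to be changed only inside the balls.

The difficulty is that a change inside a tiny ball can have a large effect at time one. To prevent this we bend the walls slightly, so that the curves leaving a triple point travel together until the next integer time. A slight bending is enough if the triple points are far apart in time. This is an arithmetic condition, and it fails only near rational points of $\partial K$. There we use the rational tangent to separate the two sides of the point.

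\subsection{Stages}

Write points of $\R^3$ as $(z,t)$, and put $\hat w=(w,1)$ for $w\in\R^2$. A covector $\ell$ defines the affine function $\ell(w)=\ell(\hat w)$ on $\R^2$, and hence a line. We write $|\ell|$ for the length of its spatial part.

The vector $p\times q$ is defined by $r(p\times q)=\det(p,q,r)$. A vector is \textbf{forward} if it is zero or has positive $t$-component. Covectors defining sides of a convex polygon are taken positive inside, and are listed counterclockwise. Any three of them then have positive determinant. For two nearby sides, $p\times q$ is a positive multiple of $\hat w$, where $w$ is the intersection of their lines.

\begin{definition}\label{d.marked}
A \textbf{marked polygon} is a convex polygon $P\subset K$ with exterior angles less than $1/100$, together with a cyclic list of integer covectors $\ell_j$, called \textbf{walls}, such that:
\begin{enumerate}
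\item Each vertex is either interior to $K$ or a rational point of $\partial K$. Vertices of the second kind are called \textbf{knots}.
\item Each vertex which is not a knot lies on a chord of $K$ meeting $P$ only at that vertex. The closed arcs of $\partial K$ cut off by these chords are pairwise disjoint and contain no knots.
\item The list has one wall for each side. Between the two sides at each knot it also has two copies of a covector defining the tangent to $K$.
\end{enumerate}
\end{definition}

Cutting the list between the two copies at each knot divides it into \textbf{chains}. If there are no knots, there is one cyclic chain. A pair $i<j$ in one chain is \textbf{near} if $j-i\le3$. A triple $i<j<k$ is \textbf{critical} if $(i,j)$ and $(j,k)$ are near. Two distinct near pairs with a common wall form a critical triple.

The three consecutive walls at an end of a chain form a \textbf{special} triple. Two of them pass through the knot, and we call the third one \textbf{outer}. The distance from a triple to a point means the distance from its sides to that point.

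\begin{definition}
A \textbf{stage} $\cS$ consists of a marked polygon and of
\begin{itemize}
\item smooth functions $Y_j$ on $\R^3$ with $Y_j-\ell_j$ periodic;
\item a smooth periodic vector field $V$ with $dt(V)=1$;
\item a closed periodic set $Z_{ijk}$ for each critical triple, the union of these sets being denoted by $Z$.
\end{itemize}
Writing $W_{ij}=dY_i\times dY_j$, we require:
\begin{enumerate}
\item[(S1)] $\det(dY_i,dY_j,dY_k)\ge0$ for all cyclically ordered triples, and $dY_j(V)\ge0$ for all $j$.
\item[(S2)] For a near pair, $W_{ij}$ is forward everywhere, and is a multiple of $V$ outside $Z$.
\item[(S3)] $Z$ is disjoint from $\R^2\times\Z$. If $i<j<k\le i+3$ lie in one chain, then $\det(dY_i,dY_j,dY_k)=0$ outside $Z_{ijk}$.
\end{enumerate}
\end{definition}

If $j-1,j,j+1$ lie in one chain, define $\Psi_j:\R^3\to\R^3$ by
$$\ell_i\circ\Psi_j=Y_i,\qquad i=j-1,j,j+1.$$
Then $\Psi_j-\mathrm{Id}$ is periodic. Let $\tau_j$ be the $t$-component of $\Psi_j$. The \textbf{distortion} of $\cS$ is $\max_j\sup|\tau_j-t|$. We also put $D(\cS)=\max_j\sup|Y_j-\ell_j|/|\ell_j|$. We write $m(\cS)$ for the length of the longest side, and $\alpha(\cS)$ for the largest angle between the lines of a near pair.

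A continuous path $t\mapsto(z(t),t)$ is \textbf{admissible} if it is an integral curve of $V$ whenever it is outside $Z$. A point of $Z$ is \textbf{$\epsilon$-settled} if the admissible paths starting from it reach the next integer time in a set of diameter at most $\epsilon$. A critical triple is \textbf{$\epsilon$-confined} if all points of $Z_{ijk}$ are $\epsilon$-settled.

A stage $\cS'$ \textbf{refines} $\cS$ if $Z'\subset Z$ and $V'=V$ outside $Z$. Then admissible paths of $\cS'$ are admissible for $\cS$. So a point of $Z'$ that is $\epsilon$-settled for $\cS$ is $\epsilon$-settled for $\cS'$.

\medskip
\noindent\textbf{The first stage.} Take a marked polygon $P$ without knots; \S\ref{sec.poly} shows that one exists. Take $w_0\in P$, and a smooth nondecreasing function $\chi$ with $\chi(t+1)=\chi(t)+1$ that is constant near the integers. Put
$$Y_j=\ell_j+(\chi(t)-t)\,\ell_j(w_0),\qquad V=\hat w_0,\qquad Z_{ijk}=\R^2\times\operatorname{supp}\chi'.$$
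The determinants in (S1) are those of the $\ell_j$ multiplied by $\chi'$, and $dY_j(V)=\chi'\ell_j(w_0)$. The $t$-component of $W_{ij}$ is that of $\ell_i\times\ell_j$. So this is a stage.

\subsection{Statement of the main lemma and proof of Theorem C}

\begin{lemma}[Main lemma]\label{l.main}
There is $C_0$, depending only on $K$, with the following property. Let $\cS$ be a stage of distortion at most $N$, where $N\ge1$. Let $\cK'$ be a finite set of rational points of $\partial K$ which contains the knots of $\cS$ and all rational points of $\partial K$ of denominator at most $C_0N$.

Then there are $N',k_1\geq1$ such that, for every $\epsilon>0$ and all small enough $\theta>0$, some refinement $\cS'$ of $\cS$ has knots $\cK'$, has distortion at most $N'$, and satisfies:
\begin{enumerate}
\item Every special triple is $\epsilon$-confined. So is every critical triple at distance more than $k_1\theta$ from $\cK'$.
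\item Suppose a critical triple $(a,b,d)$ of $\cS'$ is within $k_1\theta$ of $u\in\cK'$. Then $Z'_{abd}$ is covered by the sets $Z_{ijk}$ of the critical triples of $\cS$ within $10\,m(\cS)$ of $u$. If $u$ is a knot of $\cS$, the two special triples at $u$ suffice.
\item For each vertex $w$ of $P'$ there is an admissible path of $\cS'$, defined for all $t$, with $z(t)-tw$ bounded.
\item $m(\cS')\le2\theta$. As $\theta\to0$, the polygon $P'$ tends to $K$, $\alpha(\cS')\to0$, and
$$D(\cS')\le D(\cS)/\cos\alpha(\cS)+o(1).$$
\end{enumerate}
\end{lemma}

It is essential that $N'$ and $k_1$ do not depend on $\theta$.

\begin{proof}[Proof of Theorem C]
We first show that every stage has a refinement in which all critical triples are $\epsilon$-confined. Apply the lemma to get $\cK'$, $N'$ and $k_1$. Let $\cK''$ be the union of $\cK'$ and the rational points of $\partial K$ of denominator at most $C_0N'$. Choose $\theta$ so small that $\cK''\setminus\cK'$ is at distance more than $(k_1+100)\theta$ from $\cK'$, and let $\cS'$ be the resulting stage.

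Apply the lemma again, to $\cS'$ and $\cK''$. By item 1, only triples close to a point $u\in\cK''$ remain to be considered. By item 2, their sets are covered by the sets of special triples of $\cS'$ if $u\in\cK'$, and by the sets of triples of $\cS'$ far from $\cK'$ otherwise. All of these are $\epsilon$-confined. This proves the assertion.

We obtain stages $\cS_n$, each refining the previous one, such that every point of $Z_n$ is $2^{-n}$-settled and $P_n\to K$. Taking the successive values of $\theta$ small enough, item 4 gives a bound $D(\cS_n)\le D$ independent of $n$.

Let $F_n$ be the map from $\R^2\times\{0\}$ to $\R^2\times\{1\}$ given by the flow of $V_n$. It lifts a diffeomorphism of $\T^2$. Two admissible paths of $\cS_n$ from the same point agree until they first meet $Z_n$. So they are $2^{-n}$-close at the next integer time. In particular $|F_{n'}-F_n|\le2^{-n}$ for $n'>n$, and $F_n$ converges uniformly to a lift $F$.

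Each $Y_j$ is nondecreasing along $V_n$. So for every wall $\ell$ of $\cS_n$, every $z$ and every $J\ge1$,
$$\ell(F_n^J(z)-z,J)\ge-2D|\ell|.$$
Every supporting line of $K$ is a limit of walls. Letting $n\to\infty$, we find that $F^J(z)-z$ is within $2D$ of $JK$. Hence $\rho(F)\subset K$.

Now let $w\in\partial K$, and let $\ell$ define the tangent at $w$, with $|\ell|=1$. Fix $J$. For large $n$, take a vertex $w_n$ of $P_n$ with $J\ell(w_n)<1$, and the admissible path of item 3. Its points $z_i$ at integer times satisfy $|z_{i+1}-F(z_i)|\le2^{1-n}$. So $|z_{i+J}-F^J(z_i)|\le1$ if $n$ is large. Averaging over $i$, we find $i$ with $\ell(z_{i+J}-z_i,J)\le1$, and therefore $\ell(F^J(z_i)-z_i,J)\le2$. Since $K$ is strictly convex, these displacements divided by $J$ tend to $w$ as $J\to\infty$.

Thus $\partial K\subset\rho(F)\subset K$. By Lemma \ref{l.brown}, $\rho(F)$ is the rotation set of a homeomorphism. It is therefore convex, and equal to $K$.
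\end{proof}

The rest of the article proves Lemma \ref{l.main}. The data $\cS,N,\cK'$ are fixed and $\theta$ is small. The letter $C$ denotes constants depending only on $K$. Walls of $\cS$ are called \textit{old}.

\subsection{The new polygon}\label{sec.poly}

Divide each arc of $\partial K$ between consecutive points of $\cK'$ into equal parts of length $(1+o(1))\theta$. If $\cK'$ is empty, divide the whole boundary. Move each division point not in $\cK'$ along the inner normal by $\kappa_0\theta^2/100$, where $\kappa_0$ is the least curvature of $\partial K$. The resulting points span the \textit{model polygon}.

At a division point $w$, let $(\xi,\zeta)$ be tangential and normal coordinates. We use the \textit{rescaled coordinates} $(\xi/\theta,\zeta/\theta^2)$. In these coordinates $\partial K$ tends to a parabola, uniformly in $w$, and the division points tend to its points with integer abscissa. The limit parabolas form a compact family.

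In the limit, the line through a moved vertex parallel to the tangent meets the polygon only at that vertex. It cuts off an arc whose abscissae differ from that of the vertex by less than $1/7$. So the model polygon satisfies Definition \ref{d.marked}, except that its walls need not be integer.

Given a wall $\ell_k$, the \textbf{relative size} of a covector $p$ is the norm of $p/(\theta^2|\ell_k|)$, viewed as an affine function of the rescaled coordinates next to that wall. By compactness, Definition \ref{d.marked} persists under perturbations of the walls of small relative size, depending only on $K$, provided that tangent walls stay tangent and walls through a knot still pass through it. The following also holds:
\begin{itemize}
\item[(P)] Among $100$ consecutive walls of a chain, any three of the affine functions $\ell_k/(\theta^2|\ell_k|)$ form a basis with determinant at least $1/C$ in absolute value. So do any two of them together with the constant $1$.
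\end{itemize}

\noindent\textbf{Choice of integer walls.} Let $T=C_1N$, where $C_1$ will be fixed in \S\ref{sec.bend} and depends only on $K$. If $w$ is a division point next to wall $k$, and $(\xi,\zeta)$ are the components of $z-tw$, put
$$\|(z,t)\|_k=T^{-1}\max\big(|t|,\ |\xi|/\theta,\ |\zeta|/\theta^2\big).$$
These norms are comparable for nearby $k$. If $|\ell_k|$ is close to $1/(T\theta^2)$, the dual norm is comparable to the relative size.

Fix a large constant $\Lambda$ depending on $K$, and put $C_0=\Lambda C_1$. Suppose that a nonzero $(z,t)\in\Z^3$ has $\|(z,t)\|_k<\Lambda$. Then $|t|<\Lambda T$ and $|z-tw|\le2\Lambda T\theta$. For small $\theta$ this forces $t\neq0$ and $z/t\in\partial K$, because rational points of bounded denominator form a discrete set. So $z/t\in\cK'$, and $w$ is within $2\Lambda T\theta$ of $\cK'$.

Call a wall \textbf{slow} if it is more than $k_0=3\Lambda T+100$ places away from the ends of its chain. For a slow wall, all nonzero integer vectors have norm at least $\Lambda$. We choose the walls of $P'$ as follows.
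\begin{itemize}
\item For a slow wall, scale the model covector to length $1/(T\theta^2)$ and apply Theorem \ref{t.transf}. The error has relative size at most $C/\Lambda$.
\item For a special triple at $u$, let $v\in\Z^3$ be the primitive positive multiple of $\hat u$. Scale the outer wall so that $\ell(v)=1$. Its length is then of order $\theta^{-2}$. Approximate it by an integer covector with $\ell(v)=1$. Scale the other two walls to about $\eta_0$ times this length, where $\eta_0>0$ is a small constant depending on $K$, and approximate them by integer covectors with $\ell(v)=0$. For the tangent wall take an integer multiple of a primitive covector defining the tangent, the same on both sides of $u$. \textit{This is where the hypothesis on $K$ is used.} The errors are bounded and vanish on $v$, so they have relative size $O(\theta)$.
\item For each remaining wall, scale to length $\Lambda\theta^{-2}$ and round the coefficients.
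\end{itemize}
We get a marked polygon $P'$. All its walls satisfy
\begin{equation}\label{e.height}
|\ell'_k|\ge1/(T'\theta^2),\quad\text{with $T'$ independent of $\theta$.}
\end{equation}

\noindent\textbf{Auxiliary covectors.} We now make room to bend the walls. Let $\ell'_k$ be a wall that does not pass through a knot. Take affine coordinates $(x,y)$, uniformly equivalent to the rescaled ones, in which its side is $\{y=0,\ |x|\le1\}$ and $\ell'_k$ is a positive multiple of $y$. Write
$$\ell'_k=p_{k,1}+p_{k,2}+p_{k,3},$$
where the summands are equal multiples of $y+9ex+e$, $y-2e$ and $y-9ex+e$. Here $e>0$ is a small constant depending on $K$. These are the \textbf{auxiliary covectors} of the wall. A wall through a knot is its own unique auxiliary covector.

The auxiliary covectors, in order, are the sides of a convex polygon $\widetilde P\subset P'$, together with the tangents at the knots. The sides of $\widetilde P$ have length at least $\theta/C$, and its exterior angles are at least $\theta/C$.

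Fix $\eta_1>0$, depending on $K$, such that perturbations of $\ell'_k$ of relative size at most $\eta_1$ keep (P) and stay in the open cone spanned by $p_{k,1},p_{k,2},p_{k,3}$.

\subsection{The new functions}

Let $u_j$ be a vertex of $P$ that is not a knot, lying between the old walls $j$ and $j+1$. Fix a chord $\lambda_j$ through it as in Definition \ref{d.marked}. After a small rotation, its endpoints are not in $\cK'$. We also write $\lambda_j$ for a covector defining it.

For small $\theta$, the point $u_j$ is interior to $\widetilde P$. Let $r_j^-,r_j^+$ be the endpoints of $\lambda_j\cap\widetilde P$, in counterclockwise order. We call them \textbf{breaks}. Write $u_j=\mu r_j^-+(1-\mu)r_j^+$.

The map $\Psi_{j+1}-\Psi_j$ takes values in $\ker\ell_j\cap\ker\ell_{j+1}$. So it equals $g_j\hat u_j$, where $g_j=\tau_{j+1}-\tau_j$ and $|g_j|\le2N$. Define
\begin{equation}\label{e.half}
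\Psi_{j+1/2}=\Psi_j+\mu g_j\hat r_j^-=\Psi_{j+1}-(1-\mu)g_j\hat r_j^+.
\end{equation}
Its $t$-component is also within $N$ of $t$.

The breaks and the old knots cut $\partial\widetilde P$ into arcs, called \textbf{zones}. The zone from $r_j^-$ to $r_j^+$ is given the map $\Psi_{j+1/2}$. The zone lying beyond the side $j$ of $P$ is given the map $\Psi_j$. For an auxiliary covector $p$, put
$$U_p=p\circ\Psi,$$
where $\Psi$ is the map of a zone which $p$ touches. At an old knot we use the zone on the side of the chain of $p$. If $p$ touches two zones at a break, it vanishes there, and by \eqref{e.half} both give the same $U_p$.

The function $U_p$ is a linear combination of $Y_{j-1},Y_j,Y_{j+1}$ in zone $j$, and of $Y_{j-1},\dots,Y_{j+2}$ in zone $j+1/2$. For small $\theta$, any $100$ consecutive new walls of a chain meet at most two zones, so they involve at most four consecutive old walls. The new walls within $k_0+100$ places of an end of a chain lie in one zone.

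\begin{lemma}\label{l.tp}
The cyclic list $(U_p)$ satisfies the determinant inequalities of \emph{(S1)}. For rows involving four given consecutive old walls, the matrix expressing the $U_p$ in terms of the $Y_j$ has nonnegative minors of orders $1$, $2$ and $3$.
\end{lemma}

\begin{proof}
We pass from $(Y_j)$ to $(U_p)$ by operations given by matrices with nonnegative minors. Both statements then follow from the Cauchy--Binet formula. Three obvious operations of this kind are deleting a term, multiplying a term by a positive constant, and inserting between two consecutive terms a nonnegative combination of them.

The fourth operation is the following. Let $Y,Y',Y''$ be consecutive terms with linear parts $\ell,\ell',\ell''$, bounding a triangle $\Delta=\{\ell\ge0,\ \ell'\le0,\ \ell''\ge0\}$. Let $\ell,p_1,\dots,p_n,\ell''$ be successive supporting lines of a convex arc in $\Delta$ joining the two vertices on $\ell'$. Replace $Y'$ by the combinations of $Y,Y',Y''$ with linear parts $p_1,\dots,p_n$.

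The coefficients are nonnegative, because each $p_i$ is nonnegative at the two vertices on $\ell'$ and nonpositive at the third. The minors of order $2$ are positive multiples of the values of $\ell,-\ell',\ell''$ at the intersection of two supporting lines, which lies in $\Delta$. The minors of order $3$ are nonnegative by convexity.

Now insert each $\lambda_j$ between $\ell_j$ and $\ell_{j+1}$. At an old knot, the tangent wall plays the role of $\lambda_j$, and the knot plays the role of both breaks. By the fourth operation, replace each side $\ell_j$ by the line through $r_{j-1}^+$ and $r_j^-$. The list now describes a polygon inscribed in $\widetilde P$, with one side for each zone.

At each break, insert a side of $\widetilde P$ containing it. By the fourth operation, replace each side of the inscribed polygon by the sides of $\widetilde P$ in its zone. Finally insert the two tangent walls at each new knot. By \eqref{e.half}, every function produced in a zone is its linear part composed with the map of that zone. So the result is $(U_p)$.
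\end{proof}

For a wall $k$ not through a knot, define $\Phi_k:\R^3\to\R^3$ by $p_{k,i}\circ\Phi_k=U_{p_{k,i}}$ for $i=1,2,3$. A family $(Y'_k)$ is \textbf{permitted} if:
\begin{itemize}
\item for walls through a knot, $Y'_k=U_{\ell'_k}+\text{constant}$;
\item for the other walls, $Y'_k=G_k\circ\Phi_k$, where $G_k-\ell'_k$ is smooth, periodic, bounded by $3$, and has differential of relative size at most $\eta_1$.
\end{itemize}
Then $dY'_k$ is, at each point, a combination with positive coefficients of the $dU_p$ of the auxiliary covectors of wall $k$. Put $W'_{ab}=dY'_a\times dY'_b$. Lemma \ref{l.tp} and the Cauchy--Binet formula give, for any permitted family:
\begin{enumerate}
\item[(F1)] (S1) holds for the $Y'_k$ and the old field $V$.
\item[(F2)] If $a<b$ belong to a critical triple, $W'_{ab}$ is forward, and is a multiple of $V$ outside $Z$. The same holds for $dU_p\times dU_q$, if $p$ and $q$ are auxiliary covectors of $a$ and $b$.
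\item[(F3)] The determinant of a critical triple vanishes outside the sets $Z_{ijk}$ of the old walls that it involves.
\end{enumerate}

Let $(a,b)$ be a near pair. If the integer points are regular values of $(Y'_a,Y'_b)$, then each of them has as preimage a single curve, which is a graph over $t\in\R$. Indeed, on each plane $\{t=\text{const}\}$ this map is proper of degree one, and by (F2) its Jacobian is positive at each preimage. We call these graphs the \textbf{curves} of the pair.

We single out a \textbf{base pair} in each critical triple $a<b<d$ that is special or consists of slow walls. For a special triple it is the pair through the knot. For a slow triple it is $(b,d)$ if the auxiliary sides meet two zones separated by a break $r_j^+$, and $(a,b)$ otherwise. The remaining wall is the \textbf{third wall}. By (F1), its function is nondecreasing along the curves of the base pair.

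\begin{lemma}\label{l.good}
For a permitted family, at a point where $W'\neq0$ for the base pair, all three of $W'_{ab},W'_{bd},W'_{ad}$ are nonzero.
\end{lemma}

\begin{proof}
By (F2), $W'$ vanishes for a pair of walls exactly when $dU_p\times dU_q$ vanishes for all their auxiliary covectors $p,q$.

Suppose first that the triple lies in one zone. At the given point, $dU_p\times dU_q=A(p\times q)$ for a linear map $A$. For two slow walls, the vectors $p\times q$ span $\R^3$. For an outer wall and a wall through the knot $u$, they span a plane containing $\hat u$. So if $W'=0$ for some pair of the triple, then $W'=0$ for the base pair.

Now suppose the triple meets two zones separated by $r=r_j^-$. The case of $r_j^+$ is symmetric. Normalize the auxiliary covectors by $|p|=1$. Those of the triple satisfy $p(r)=O(\theta^2)$. By \eqref{e.half}, the coefficients of $Y_{j-1},Y_j,Y_{j+1}$ in $U_p$ are, up to $O(\theta^2)$, the coordinates of $p$ in the basis $\ell_{j-1},\ell_j,\ell_{j+1}$. The coefficient $\gamma(p)$ of $Y_{j+2}$ is $0$ before the break, and is a fixed positive multiple of $p(r)$ after it.

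As $\theta\to0$, the break tends to a point of $\partial K$ interior to the triangle $\{\ell_{j-1}\ge0,\ \ell_j\le0,\ \ell_{j+1}\ge0\}$, and $p$ tends to the tangent at that point. So the first three coefficients tend to positive limits. Also, for $p<q$, the three minors of order $2$ in the columns $j-1,j,j+1$ are positive: they have main terms of order $\theta$, given by the values of $\ell_{j+1},-\ell_j,\ell_{j-1}$ near $r$.

If one of $W_{j-1,j},W_{j-1,j+1},W_{j,j+1}$ is nonzero at the given point, it follows from Lemma \ref{l.tp} and (S2) that every $dU_p\times dU_q$ is nonzero, and we are done.

Otherwise $dY_{j-1},dY_j,dY_{j+1}$ are multiples of one covector $\omega$. We have $\omega\times dY_{j+2}\ne0$, since $W'_{ab}\neq0$. By (S2) we can take the multiples nonnegative, and they are not all zero. Hence
$$dU_p=E(p)\,\omega+\gamma(p)\,dY_{j+2},\qquad E(p)>0,\qquad E(p)/E(q)=1+o(1).$$
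If $p<q$ and $\gamma(p)>0$, the bounds on the sides and angles of $\widetilde P$ give $q(r)\ge p(r)+\theta^2/C$. So $\gamma(q)\ge(1+1/C)\gamma(p)$. Therefore $dU_p\times dU_q\ne0$ exactly when $\gamma(q)>0$. Since $W'_{ab}\ne0$, some auxiliary covector of $b$ has $\gamma>0$. Then all those of $d$ have $\gamma>0$, and so $W'_{bd},W'_{ad}\ne0$.
\end{proof}

\subsection{Bending the walls}\label{sec.bend}

Call a critical triple \textbf{ordinary} if all walls within $40$ places of it are slow. Every critical triple at distance more than $k_1\theta$ from $\cK'$ is ordinary, if $k_1=2k_0+200$.

Let $\Psi$ be the map of a zone met by a given run of $100$ consecutive new walls of a chain. By \eqref{e.half}, the auxiliary covectors of these walls satisfy
\begin{equation}\label{e.flat}
|U_p-p\circ\Psi|\le CN\theta^2|p|.
\end{equation}
For the slow walls $k$ of the run this gives
\begin{equation}\label{e.flat2}
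\|\Phi_k-\Psi\|_k\le CN/T,\qquad|t\circ\Phi_k-t|\le CN.
\end{equation}

\medskip
\noindent\textbf{Step 1: separating the crossings.} We choose functions $G_k^0$ for the slow walls, with $G_k^0-\ell'_k$ periodic and as small in $C^1$ as we wish for the norm $\|\cdot\|_k$, such that for some $s>0$ depending only on $K$:
\begin{itemize}
\item[$(*)$] At no point of $\R^3$ are four functions $G_k^0$, with indices within $40$ places of each other, all within $s$ of $\Z$.
\end{itemize}
We use at most half of the allowance $\eta_1$. By (P), any three such functions then form a uniformly bi-Lipschitz chart of $\R^3$.

Choose the functions one at a time. When treating $k$, let $X$ be the set of points where three functions already chosen, with indices within $40$ places of $k$, take integer values. It is periodic and has at most $C$ points in each unit ball.

Nonzero integer vectors have norm at least $\Lambda$. So we can colour $X$ periodically with $n\le C$ colours, in such a way that points of the same colour are more than $2$ apart. Put $e_i=10^{-i}e_0$, with $e_0$ small. Starting from $\ell'_k$, treat the colours $i=1,\dots,n$ in turn. At each point of colour $i$, add a bump of radius $1$ and height $0$ or $e_i$, so that the value at that point is at distance at least $e_i/2$ from $\Z$. Later colours change this value by at most $e_i/9$.

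The resulting $G_k^0$ is at distance at least $e_n/4$ from $\Z$ on $X$. A point where three earlier functions are within $s$ of $\Z$ is within $Cs$ of $X$. This gives $(*)$ for small $s$. For the other walls put $G_k^0=\ell'_k$.

Given a small vector of constants $\bc=(c_k)$, let $Y_k^{\bc}=G_k^0\circ\Phi_k+c_k$. For walls through a knot, let $Y_k^{\bc}=U_{\ell'_k}+c_k$. By Sard's theorem, fix a very small $\bc^0$ for which the integer points are regular values for all near pairs. Below, $\bc$ ranges over a small neighbourhood of $\bc^0$.

\medskip
\noindent\textbf{Step 2: moving the crossings to integer times.} A \textbf{crossing} of an ordinary triple is a point $x$ where its three functions $G_k^0$ take integer values. Let $d$ denote the third wall, whatever its place in the triple.

Consider the curve of the base pair with the same integer values as $x$. Let $z_x(\bc)$ be its point at an integer time nearest to $t(x)$, the choice being made periodically. By (P) and \eqref{e.flat2},
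$$\|\Phi_d(z_x)-x\|_d\le C(N/T+|\bc|).$$
So the number $\kappa_x(\bc)=Y_d^{\bc}(z_x)-G_d^0(x)$ satisfies the same bound.

Let $\beta_x$ be a standard bump, equal to $1$ on the ball of radius $s_1$ about $x$ and supported in the ball of radius $2s_1$. Here $s_1$ is a small fixed multiple of $s$. For each crossing, subtract $\kappa_x\,\beta_x\circ\Phi_d$ from $Y_d^{\bc}$.

Now fix $C_1=T/N$ so large that $N/T$ is much smaller than $\eta_1s_1$. By $(*)$ and \eqref{e.flat2}, the functions $\beta_x\circ\Phi_d$ have disjoint supports for distinct crossings whose triples are within $20$ places of each other. So the family stays permitted, and the base pair is unchanged on the support of its bump. The three walls now take their integer values at $z_x$.

For a special triple, let $\ell,\ell^*$ be the walls through the knot, and $d$ the outer wall. For $(n,n^*)\in\Z^2$, consider the curve of the base pair with these values. Choose $\kappa_{n,n^*}(\bc)\in[-1,1]$, periodically and smoothly in $\bc$, so that $Y_d^{\bc}-\kappa_{n,n^*}$ is an integer at some point of the curve with integer time. Subtract from $Y_d^{\bc}$ the function
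$$\sum_{n,n^*}\kappa_{n,n^*}\,\beta(U_\ell-n,\ U_{\ell^*}-n^*),$$
where $\beta$ is a fixed bump, equal to $1$ near $0$ and supported in $(-\frac12,\frac12)^2$.

The triple lies in one zone, so this is a function of $\Phi_d$. Its differential has relative size at most $C\eta_0$, so the family stays permitted if $\eta_0$ is small. Translation by the primitive vector $v$ preserves the curve and increases the outer function by exactly $1$. Hence every integer value of the outer function is now taken on the curve at an integer time.

Call the resulting functions $Y_k^*$. For every ordinary or special triple and every triple of integer values, \textit{the three functions take these values at some point with integer time}. We call \textbf{core} the interior of a set where one of the bumps equals $1$. The common level set of the three functions lies in a core. In the ordinary case this follows from (P) and \eqref{e.flat2}.

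\medskip
\noindent\textbf{Step 3: general position.} We claim that for almost every $\bc$:
\begin{enumerate}
\item[(G1)] The integer points are regular values of $(Y_a^*,Y_b^*)$ for every near pair.
\item[(G2)] Let $A$ be a common integer level set of an ordinary or special triple. No other wall within $20$ places of the triple, in its chain, takes an integer value on $A$. No curve of a near pair outside the triple meets $A$.
\end{enumerate}

First, at each point, the values of a near pair depend submersively on the constants with indices within $6$ places of the pair. Indeed, at most one wall of the pair is affected by a bump at that point. Where the bump is less than $1$, we use the two constants of the pair. Where it equals $1$, the affected function depends on the two constants of the base pair, through $\kappa$. Both partial derivatives are nonzero, by Lemma \ref{l.good} at the point where $\kappa$ was defined. At least one of these two constants does not belong to the other wall of the pair. So the dependence is submersive, and (G1) follows from the parametric form of Sard's theorem.

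For an ordinary triple, the first statement of (G2) follows from $(*)$ and \eqref{e.flat2}. For a special triple, $A$ is a fibre of the map of its zone. Each wall $k$ in question is constant on $A$, and its value can be changed through $c_k$ without moving $A$. So it is not an integer for almost every $\bc$.

It remains to consider near pairs that are further away or in another chain. Such a pair and the base pair are controlled by disjoint sets of constants. So the four functions depend submersively on $\bc$ in the core. For almost every $\bc$, they have no common integer value there, since the core has dimension $3$. This proves the claim. Fix such a $\bc$.

\subsection{The new vector field and the end of the proof}

Let $A$ be as in (G2), for a triple $a<b<d$. The function of the third wall is monotone along the base curve. So $A$ is a compact arc of this curve, and it contains a point with integer time. Let $y_A$ be its first point.

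By (F3) and (S3), the third function is constant along the base curve near integer times. So $y_A$ is not at an integer time, and $A$ continues from $y_A$ at least until the next integer time. By (G1), the fields $W^*$ of the near pairs of the triple are nonzero on $A$ and tangent to it. We write $\widehat W$ for such a field normalized by $dt(\widehat W)=1$.

By (G2), distinct arcs are disjoint. Choose, periodically, neighbourhoods $\cN_A$ with disjoint closures contained in the cores. Take them so small that the closure of $\cN_A$ meets no curve of a near pair outside the triple, and no integer level set of a wall strictly between $a$ and $b$.

By Gronwall's inequality, $y_A$ has a neighbourhood $\cN'_A$ with the following property:
\begin{itemize}
\item[$(**)$] A path starting in $\cN'_A$, with velocity in the convex hull of the fields $\widehat W$ of the near pairs of the triple, stays in $\cN_A$ until the next integer time. At that time it is within $\epsilon/2$ of the point of $A$.
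\end{itemize}

Add to each third wall a small positive multiple of its bumps. The third function is strictly below its integer value before $y_A$. So the common level set of the triple moves along the base curve to just before $y_A$, and lies in $\cN'_A$.

Then add much smaller generic constants to all the functions, and call the result $Y'_k$. This family is permitted. Neither change affects the differentials of the triple on $\cN_A$, and the properties of $\cN_A$ persist. By Sard's theorem we may assume:
\begin{itemize}
\item the integer points are regular values for near pairs and for critical triples;
\item the curves of two disjoint near pairs do not meet.
\end{itemize}
Thus curves of distinct near pairs meet only at \textbf{triple points}, where the three functions of a critical triple are integers. These points are finitely many modulo $\Z^3$. For ordinary and special triples, they lie in the sets $\cN'_A$.

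\medskip
\noindent\textbf{The sets $Z'_{abd}$.} Choose, periodically, small disjoint closed balls around the triple points. Take each one inside the open set where the determinant of its triple is positive. For ordinary and special triples, take it inside $\cN'_A$. For the other triples, take it away from all the $\cN_A$. Let $Z'_{abd}$ be the union of the balls of the triple $(a,b,d)$.

By (F3), $Z'_{abd}$ is covered by the old sets $Z_{ijk}$ of the walls involved. This gives $Z'\subset Z$ and item 2 of Lemma \ref{l.main}. Indeed, the old walls used in the zone containing $u$ lie within $10\,m(\cS)$ of $u$, and a zone ending at an old knot uses only the special triple.

\medskip
\noindent\textbf{The field $V'$.} Using periodic cutoff functions supported in slightly larger neighbourhoods, replace $V$ by $\widehat W_{ab}$ on each $\cN_A$. Call the result $V_0$.

For each near pair $(a,b)$, choose a periodic cutoff function $\varphi_{ab}$. It is equal to $1$ near the part of the curves of the pair outside the open balls. It is supported in a thin neighbourhood of these curves, away from the triple points. We can take the supports pairwise disjoint. We can also take the support of $\varphi_{ab}$ disjoint from the integer level sets of the walls strictly between $a$ and $b$, since these meet the curves only at triple points. Put
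$$V'=\sum\varphi_{ab}\,\widehat W_{ab}+\Big(1-\sum\varphi_{ab}\Big)V_0.$$
By (F2), $V'=V$ outside $Z$.

\medskip
\noindent\textbf{The functions of $\cS'$.} Let $\sigma$ be smooth and nondecreasing, with $\sigma(x+1)=\sigma(x)+1$, $|\sigma(x)-x|\le1$, and $\sigma'=0$ outside the $\delta$-neighbourhood of $\Z$. The functions of the new stage are $\sigma\circ Y'_k$, for a very small $\delta$.

Their differentials are nonnegative multiples of the $dY'_k$. So the determinant inequalities persist, and the fields of near pairs stay forward. By (F1), $dY'_k(V)\ge0$ for all $k$, and $dY'_k(\widehat W_{ab})\ge0$ unless $k$ is strictly between $a$ and $b$. In that case $\sigma\circ Y'_k$ is locally constant wherever $\widehat W_{ab}$ was used. This proves (S1).

For small $\delta$, the field of a near pair is supported in the union of the balls and the set $\{\varphi_{ab}=1\}$. This gives (S2). Likewise, the determinant of a critical triple is supported in its balls, which gives (S3). So $\cS'$ is a stage, and it refines $\cS$.

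\medskip
\noindent\textbf{Item 1.} The only ball meeting $\cN_A$ is that of the triple point belonging to $A$. On $\cN_A$, the field $V'$ is a convex combination of the fields $\widehat W$ of the near pairs of the triple. Whenever an admissible path leaves this ball, it therefore follows a path as in $(**)$, until it returns to the ball or reaches the next integer time. So the points of the ball are $\epsilon$-settled. Hence all ordinary and special triples are $\epsilon$-confined.

\medskip
\noindent\textbf{Item 3.} A curve of two consecutive walls of a chain is tangent to $V'$ outside the balls, so it is admissible. Both linear forms are bounded along it. So $z(t)-tw$ is bounded, where $w$ is the common vertex of the two walls.

\medskip
\noindent\textbf{The distortion.} Take three consecutive walls of a chain, and the map $\Psi$ of a zone that they meet. By \eqref{e.flat},
$$|\sigma\circ Y'_k-\ell'_k\circ\Psi|\le4+CN\theta^2|\ell'_k|.$$
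By (P), $dt=\sum x_k\ell'_k$ with $|x_k|\le C/(\theta^2|\ell'_k|)$. Using \eqref{e.height}, the new $\tau$ is therefore within $C(N+T')$ of the $t$-component of $\Psi$. That component is within $N$ of $t$. So we can take $N'=N+C(N+T')$, which does not depend on $\theta$ or $\epsilon$.

\medskip
\noindent\textbf{Item 4.} The statements about the polygon are clear. Write $U_p=\sum A_jY_j$. Then $p=\sum A_j\ell_j$ with $A_j\ge0$, and the normals of the old walls involved are within an angle $\alpha(\cS)$ of each other. Hence
$$|U_p-p|\le D(\cS)\sum A_j|\ell_j|\le D(\cS)\,|p|/\cos\alpha(\cS).$$
The lengths of the auxiliary covectors of wall $k$ add up to $(1+o(1))|\ell'_k|$. The function $\sigma\circ Y'_k$ differs from the sum of their functions $U_p$ by at most $4$. Since $|\ell'_k|\to\infty$, the bound on $D(\cS')$ follows.

This completes the proof of Lemma \ref{l.main}, and with it the proof of Theorem C. \qed

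\begin{thebibliography}{BdCH16}

\bibitem[AZ15]{az} S.~Addas-Zanata, \emph{Uniform bounds for diffeomorphisms of the torus and a conjecture of Boyland}, J. London Math. Soc. \textbf{91} (2015), 537--553.

\bibitem[BM90]{bm} M.~Barge and J.~Martin, \emph{The construction of global attractors}, Proc. Amer. Math. Soc. \textbf{110} (1990), 523--525.

\bibitem[BCL20]{bcl} F.~B\'eguin, S.~Crovisier and F.~Le Roux, \emph{Fixed point sets of isotopies on surfaces}, J. Eur. Math. Soc. \textbf{22} (2020), 1971--2046.

\bibitem[BdCH16]{bch} P.~Boyland, A.~de Carvalho and T.~Hall, \emph{New rotation sets in a family of torus homeomorphisms}, Invent. Math. \textbf{204} (2016), 895--937.

\bibitem[Bro60]{br} M.~Brown, \emph{Some applications of an approximation theorem for inverse limits}, Proc. Amer. Math. Soc. \textbf{11} (1960), 478--483.

\bibitem[Cas59]{cas} J.~W.~S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

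\bibitem[D\'av13]{dav} P.~D\'avalos, \emph{On annular maps of the torus and sublinear diffusion}, arXiv:1311.0046.

\bibitem[Fra89]{fr} J.~Franks, \emph{Realizing rotation vectors for torus homeomorphisms}, Trans. Amer. Math. Soc. \textbf{311} (1989), 107--115.

\bibitem[FM90]{fm} J.~Franks and M.~Misiurewicz, \emph{Rotation sets of toral flows}, Proc. Amer. Math. Soc. \textbf{109} (1990), 243--249.

\bibitem[GM88]{gm} T.~N.~T. Goodman and C.~A. Micchelli, \emph{Corner cutting algorithms for the B\'ezier representation of free form curves}, Linear Algebra Appl. \textbf{99} (1988), 225--252.

\bibitem[KPR18]{kpr} A.~Kocsard and F.~Pereira-Rodrigues, \emph{Rotational deviations and invariant pseudo-foliations for periodic point free torus homeomorphisms}, Math. Z. \textbf{290} (2018); arXiv:1704.04788.

\bibitem[KPS16]{kps} A.~Koropecki, A.~Passeggi and M.~Sambarino, \emph{The Franks--Misiurewicz conjecture for extensions of irrational rotations}, arXiv:1611.05498.

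\bibitem[KT14]{kt} A.~Koropecki and F.~A. Tal, \emph{Strictly toral dynamics}, Invent. Math. \textbf{196} (2014), 339--381.

\bibitem[Kwa92]{kw1} J.~Kwapisz, \emph{Every convex polygon with rational vertices is a rotation set}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 333--339.

\bibitem[Kwa95]{kw2} J.~Kwapisz, \emph{A toral diffeomorphism with a nonpolygonal rotation set}, Nonlinearity \textbf{8} (1995), 461--476.

\bibitem[LC05]{lc} P.~Le Calvez, \emph{Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer}, Publ. Math. IH\'ES \textbf{102} (2005), 1--98.

\bibitem[LT18]{lt} P.~Le Calvez and F.~A. Tal, \emph{Forcing theory for transverse trajectories of surface homeomorphisms}, Invent. Math. \textbf{212} (2018), 619--729.

\bibitem[MZ89]{mz} M.~Misiurewicz and K.~Ziemian, \emph{Rotation sets for maps of tori}, J. London Math. Soc. \textbf{40} (1989), 490--506.

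\bibitem[PS18]{ps} A.~Passeggi and M.~Sambarino, \emph{Deviations in the Franks--Misiurewicz conjecture}, arXiv:1803.03294.

\end{thebibliography}

\end{document}
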